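\documentclass[10pt]{amsart}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{prop}{Proposition}
\newtheorem*{thmA*}{Theorem A}
\newtheorem*{thmB*}{Theorem B}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}

\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\fu{{\mathfrak u}}
\newcommand\cT{{\mathcal T}}
\newcommand\cS{{\mathcal S}}
\newcommand\be{\beta}
\newcommand\ga{\gamma}
\newcommand\de{\delta}
\newcommand\ep{\varepsilon}
\newcommand\ssm{\smallsetminus}
\newcommand\ov{\overline}
\newcommand\noin{\noindent}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Singular loci of symplectic Schubert varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


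\begin{abstract}
We determine the irreducible components of the singular locus of any
Schubert variety in the flag manifold of $\Sp_{2n}(\C)$. Each component
is indexed by a signed permutation which is recovered from two of its
initial segments, and these differ from the corresponding segments for
the given variety in at most four entries. It follows that the number
of components is bounded by a polynomial in $n$, and that they can be
listed in polynomial time. The proof rests on a torus equivariant
version of Zak's theorem on the Gauss map.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about a Schubert variety $X_w$ in a flag manifold $G/B$
is where it is singular. The locus $\Sing X_w$ is a union of smaller
Schubert varieties $X_x$, and the {\em singular locus problem} asks for
the maximal ones, in terms of the Weyl group element $w$. In Lie type A,
an answer was conjectured by Lakshmibai and Sandhya \cite{LSa} in 1990.
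The problem was solved a decade later, independently, by Billey and
Warrington \cite{BW}, Cortez \cite{C}, Kassel, Lascoux, and Reutenauer
\cite{KLR}, and Manivel \cite{M}. Their work shows that there are only
polynomially many components, and that one can find them without
searching through the Bruhat interval below $w$.

Much is known in the other Lie types about whether a {\em given} point
is singular; see \cite{BL} for a survey. Lakshmibai \cite{La} computed
the tangent spaces for the classical groups, while Kumar \cite{Ku} and
Carrell and Kuttler \cite{CK} found uniform criteria for smoothness.
The smooth Schubert varieties were characterized by pattern avoidance
in \cite{B, BP}. The components themselves were obtained for minuscule
and cominuscule Schubert varieties by Brion and Polo \cite{BrP}. For a
general $w$, however, the pointwise criteria leave exponentially many
elements to examine. To our knowledge, no description of the components
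has been given in type C, nor even a polynomial bound on their number.
The aim of this paper is to supply both.

Our approach is to study the transversal slice $N$ to $X_w$ along a
component $X_x$ of its singular locus. This is an isolated singularity
with a torus action. Each invariant curve in $N$ gives rise to a limit
of tangent spaces at the vertex, called its {\em Peterson translate} in
\cite{CK}. Carrell and Kuttler deduce smoothness when two such limits
agree with the span of the tangent lines to all the invariant curves.
We prove that two curves which bound an invariant plane in $N$ never
have the same limit. The argument is modelled on the proof, by means of
a connectedness theorem, of Zak's result that the Gauss map of a smooth
nonlinear projective variety is finite \cite{FL, Z}. Since the root
system leaves very little room for the two limits to differ, we obtain
strong restrictions on the Bruhat interval $[x,w]$.

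Two features of the symplectic group require care. A tangent vector to
$N$ need not be tangent to any invariant curve, even if it is a weight
vector. Moreover, two curves whose roots form an obtuse angle can bound
an invariant plane in $N$ (Example \ref{C3ex}). We determine how their
limits differ in this case, and single out one curve, the {\em leading}
curve, along which these planes cause no difficulty.

\medskip

We now state the main theorems. Let $[a]:=\{1,\ldots,a\}$ and
$\ov{i}:=2n+1-i$. The Weyl group of $\Sp_{2n}(\C)$ is
\[
W_n:=\{w\in S_{2n}\ |\ w(\ov{i})=\ov{w(i)} \ \text{ for all } i\},
\]
with length function $\ell$ and Bruhat order $\leq$. We write
$w[a]:=\{w(1),\ldots,w(a)\}$. Suppose that $I\subset J$ are subsets of
$[2n]$ with $a$ and $b$ elements, where $1\leq a\leq b\leq n$. If the set
\[
\{z\in W_n\ |\ z\leq w,\ z[a]=I,\ z[b]=J\}
\]
is nonempty, then it has a greatest element, which we denote by
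$w_{I,J}$. Lemma \ref{maxlem} computes $w_{I,J}$ in $\ell(w)$ steps from
any reduced word for $w$.

\begin{thmA*}
Let $w\in W_n$, and let $X_x$ be an irreducible component of $\Sing X_w$.

\medskip
\noin
{\em (a)} There exist $a\leq b$ in $[n]$ such that $x=w_{x[a],x[b]}$.

\medskip
\noin
{\em (b)} We have $|x[c]\ssm w[c]|\leq 4$ for every $c\in [n]$.

\medskip
\noin
{\em (c)} The codimension of $X_x$ in $X_w$ is less than $6n$.
\end{thmA*}

For $x\leq w$, let $t_w(x)$ be the number of pairs $(i,j)$ such that
\[
i<j\leq \ov{i}, \qquad x(i)<x(j), \qquad \text{and} \qquad
x\cdot (i,j)\leq w \ \text{ in } S_{2n}.
\]
Define $\cS(w)$ to be the set of all elements $x=w_{I,J}$ which satisfy
\[
|I\ssm w[a]|\leq 4, \qquad |J\ssm w[b]|\leq 4, \qquad \text{and} \qquad
t_w(x)>\ell(w)-\ell(x).
\]

\begin{thmB*}
For any $w\in W_n$, the irreducible components of $\Sing X_w$ are the
varieties $X_x$, where $x$ runs over the maximal elements of $\cS(w)$.
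There are $O(n^{18})$ of them, and they can be listed in time polynomial
in $n$.
\end{thmB*}

\noin By pulling back to $G/B$, Theorem B applies to every symplectic
partial flag manifold. In contrast to the type A results cited above,
our list $\cS(w)$ is redundant, and we do not classify the slices $N$ up
to isomorphism. No attempt has been made to optimize the exponent $18$.

The paper is arranged as follows. Section \ref{prelims} recalls the
facts we need about signed permutations and slices. Section \ref{limits}
proves the tangency theorem and works out its consequences for the root
system of type C. Section \ref{singloci} contains the proofs of the main
theorems, some examples, and a restatement in terms of rank conditions.

\section{Preliminaries}
\label{prelims}

This section fixes our notation and collects background material on the
Bruhat order and on the local structure of Schubert varieties. We refer
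to \cite{BB, BL} for further details.

\subsection{Signed permutations and roots}

Let $G:=\Sp_{2n}(\C)$ preserve a symplectic form on $\C^{2n}$ which
pairs $e_i$ with $e_{\ov{i}}$. Let $B$, $T$, and $U$ be the subgroups of
upper triangular, diagonal, and unipotent {\em lower} triangular
matrices in $G$. The Schubert variety $X_w$ is the closure of $BwB/B$,
and has dimension $\ell(w)$.

For $x\in S_{2n}$, set $r_x(c,e):=|x[c]\cap [e]|$. Then $x\leq w$ if and
only if $r_x\geq r_w$, and this order restricts to the Bruhat order on
$W_n$. For $x,w\in W_n$, the function $r_x-r_w$ is invariant under the
{\em mirror symmetry} $(c,e)\mapsto (2n-c,2n-e)$, so it suffices to test
$c\leq n$. If $i<j$ and $x(i)<x(j)$, then $r_x-r_{x\cdot(i,j)}$ is the
characteristic function of the rectangle
\[
R_{ij}:=[i,j-1]\times [x(i),x(j)-1].
\]
Two permutations which agree outside a set of positions compare in the
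same way as their patterns in those positions.

Let $\ep_i$ be the character $t\mapsto t_{ii}$ of $T$, so that
$\ep_{\ov{i}}=-\ep_i$. The set $\Phi^+$ of positive roots consists of the
$\ep_i-\ep_j=\ep_{\ov{j}}-\ep_{\ov{i}}$ with $1\leq i<j\leq 2n$. The
reflection $s_\ga$ in $\ga=\ep_i-\ep_j$ is $(i,j)(\ov{i},\ov{j})$ if
$\ga$ is short, and $(i,\ov{i})$ if $\ga=2\ep_i$ is long. We have
$x<xs_\ga$ if and only if $x(i)<x(j)$. When $i<j\leq \ov{i}$, the {\em
support} of $\ep_i-\ep_j$ is the interval $[i,j-1]\cap[n]$. For $c\leq n$,
the reflection $s_\ga$ preserves $[c]$ exactly when $c\notin\supp\ga$.

Every root can be written as $\ep_i+\ep_j$ with $i,j\in[2n]$, possibly
equal. We call $i$ and $j$ its {\em ends}, and $\min(i,\ov{i})$ and
$\min(j,\ov{j})$ its {\em indices}.

\begin{defn}
Two positive roots are {\em separated} if they have no common end. They
are {\em disjoint} if they have no common index, and {\em obtuse} if
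they are separated but not disjoint.
\end{defn}

An obtuse pair has the form
\begin{equation}
\label{obtuse}
\ga=\ep_i-\ep_j, \qquad \de=\ep_j-\ep_k, \qquad i<j<k, \qquad k\neq \ov{i}.
\end{equation}
Replacing $(i,j,k)$ by $(\ov{k},\ov{j},\ov{i})$ interchanges $\ga$ and
$\de$, so we can always arrange that $j\leq n$. Any two separated roots
$\ga$, $\de$ form a base of the root system in the lattice $\Z\ga+\Z\de$.

The next lemma is well known; see for instance \cite{Ma}. We include the
proof because it gives the rule for computing $w_{I,J}$.

\begin{lemma}
\label{maxlem}
Let $C$ be a left coset of a standard parabolic subgroup of $W_n$. If
the set $\{z\in C\ |\ z\leq w\}$ is nonempty, then it has a greatest
element $m(w,C)$. For any simple reflection $s$ with $sw<w$, we have
\[
m(w,C)=\begin{cases}
m(sw,C) & \text{if $sz>z$ for all $z\in C$}, \\
s\,m(sw,sC) & \text{if $sz<z$ for all $z\in C$}, \\
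\max\left(m(sw,C),\, s\,m(sw,C)\right) & \text{if $sC=C$},
\end{cases}
\]
where one side is defined if and only if the other is.
\end{lemma}
\begin{proof}
The result is clear for $w=1$, and exactly one of the three cases
occurs. By the lifting property \cite[Prop.\ 2.2.7]{BB}, we have $z\leq w$
if and only if $\min(z,sz)\leq sw$, and the map $z\mapsto \max(z,sz)$
preserves the order. The lemma follows by induction on $\ell(w)$.
\end{proof}

\subsection{Slices}
\label{slices}

From now on we fix $w\in W_n$. Let $T$ act on $U$ by $g\mapsto t^{-1}gt$,
so that the matrix entry $g_{ji}$ has weight $\ep_i-\ep_j$. The entries
with $i<j\leq \ov{i}$ identify $U$ with a $T$-module
$\fu=\bigoplus_{\ga\in\Phi^+}\fu_\ga$, and the identity matrix with $0$.
The line $\fu_\ga$ is a root subgroup, which we also denote by $U_\ga$.
These lines are the only irreducible $T$-stable closed curves in $\fu$.
We identify a $T$-stable subspace of $\fu$ with its set of roots.

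For $x\leq w$, choose a representative $\dot{x}\in G$ and define the
{\em slice}
\[
N(x):=\{g\in U\cap \dot{x}^{-1}U\dot{x}\ |\ \dot{x}gB\in X_w\}.
\]
This is a closed $T$-stable subvariety of $\fu$. It is irreducible of
dimension $\ell(w)-\ell(x)$, and $\dot{x}g\in BwB$ for general $g\in N(x)$
\cite{R}. The open subset $X_w\cap \dot{x}UB/B$ is the product of $N(x)$
and an affine space \cite[Lemma A.4]{KL}, so $N(x)$ is smooth at $g$ if
and only if $X_w$ is smooth at $\dot{x}gB$. If $g\neq 0$, then the latter
point lies in a cell $ByB/B$ with $y>x$.

The curve $U_\ga$ is contained in $N(x)$ exactly when $\ga$ belongs to
\[
\Gamma(x):=\{\ga\in\Phi^+\ |\ x<xs_\ga\leq w\}.
\]
Let $\cT(x)\supset\Gamma(x)$ be the set of roots of the Zariski tangent
space to $N(x)$ at $0$. The scheme $X_w$ is the intersection of $G/B$
with the type A Schubert variety indexed by $w\in S_{2n}$ \cite[Prop.\
6.1.1.2]{LR}. By \cite{LSe}, the tangent space to the latter at $x$ has a
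basis of root vectors indexed by the transpositions $(i,j)$ with
$x\cdot(i,j)\leq w$. Therefore, for $i<j$,
\begin{equation}
\label{tangent}
\ep_i-\ep_j\in \cT(x) \ \Longleftrightarrow \
x(i)<x(j) \ \text{ and } \ r_x>r_w \text{ on } R_{ij}.
\end{equation}
In particular $|\cT(x)|=t_w(x)$, and
\begin{equation}
\label{test}
X_x\subset \Sing X_w \ \Longleftrightarrow \ t_w(x)>\ell(w)-\ell(x).
\end{equation}
A long root in $\cT(x)$ lies in $\Gamma(x)$. For a short root
$\ga=\ep_i-\ep_j$, the function $r_x-r_{xs_\ga}$ is the sum of the
characteristic functions of $R_{ij}$ and its mirror image. These
rectangles meet only if they contain $(n,n)$. Hence, for $i<j$,
\begin{equation}
\label{noncurve}
\ep_i-\ep_j\in \cT(x)\ssm\Gamma(x) \ \Longrightarrow \
i\leq n<j \ \text{ and } \ x(i)\leq n<x(j).
\end{equation}

The coordinate ring of $N(x)$ is positively graded by the height of
roots. Its $T$-weights span a pointed cone, the {\em weight cone} of
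$N(x)$. Since $N(x)$ is irreducible, this is also the cone of the closure
of a general $T$-orbit. Each face of dimension $d$ therefore gives a
$d$-dimensional orbit in $N(x)$, whose nonzero coordinates have weights
in that face. In particular, the weight cone is spanned by $\Gamma(x)$.

\subsection{Linked roots}

For separated roots $\ga$ and $\de$, set
$T_{\ga\de}:=\ker\ga\cap\ker\de$.

\begin{defn}
Two separated roots $\ga,\de\in\Gamma(x)$ are {\em linked} at $x$ if
$xs_\ga s_\de\leq w$ or $xs_\de s_\ga\leq w$.
\end{defn}

\begin{lemma}
\label{linklem}
The following conditions on separated roots $\ga,\de\in\Gamma(x)$ are
equivalent:

\medskip
\noin
{\em (a)} $\ga$ and $\de$ are linked at $x$;

\medskip
\noin
{\em (b)} $N(x)$ contains one of the surfaces $U_\ga U_\de$ and
$U_\de U_\ga$;

\medskip
\noin
{\em (c)} the fixed locus of $T_{\ga\de}$ in $N(x)$ has dimension at
least two.

\medskip
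\noin
They hold if $N(x)$ is smooth, or if $\ga$ and $\de$ span a face of the
weight cone of $N(x)$.
\end{lemma}
\begin{proof}
Let $H\subset G$ be the semisimple subgroup of rank two with simple roots
$\ga$ and $\de$. The fixed locus of $T_{\ga\de}$ in $U$ is $U\cap H$. As
$x$ sends $\ga$ and $\de$ to positive roots, conjugation by $\dot{x}$
carries $U\cap H$ into $U$ and $B\cap H$ into $B$. It follows that $X_w$
meets the flag variety $\dot{x}HB/B$ of $H$ in a union of Schubert
varieties, and that the fixed locus in (c) is the part of this union in
the open cell $U\cap H$. Each of the three conditions says that the union
contains a Schubert surface. If $N(x)$ is smooth, then the fixed locus is
smooth and contains $U_\ga$ and $U_\de$, so (c) holds. If $\ga$ and $\de$
span a face, then the orbit of that face is fixed by $T_{\ga\de}$, and
(c) holds again.
\end{proof}

\section{Limits of tangent spaces}
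\label{limits}

Throughout this section, we assume that $X_x$ is an irreducible component
of $\Sing X_w$, and set $N:=N(x)$ and $m:=\dim N$. Thus $0$ is the only
singular point of $N$, and $N(y)$ is smooth whenever $x<y\leq w$.

\subsection{A tangency theorem}

For $\ga\in\Gamma(x)$, let $\tau_\ga$ be the limit of the tangent spaces
$T_gN\subset\fu$ as $g$ tends to $0$ along $U_\ga$. This Peterson
translate \cite{CK} is $T$-stable, so it is a set of $m$ roots contained
in $\cT(x)$.

If $\ga$ and $\de$ are linked at $x$, let $S\subset N$ be a surface as in
Lemma \ref{linklem}(b). Then $S\cong\C^2$, with coordinates $u$, $v$ of
weights $\ga$, $\de$, and with axes $U_\ga$, $U_\de$. Since $S$ is smooth
at $0$, both $\tau_\ga$ and $\tau_\de$ contain $\ga$ and $\de$.

\begin{prop}
\label{zak}
If $\ga$ and $\de$ are linked at $x$, then $\tau_\ga\neq\tau_\de$.
\end{prop}
\begin{proof}
Suppose that $\tau_\ga=\tau_\de=\tau$, and let $\pi:N\to\tau$ be the
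coordinate projection. The set of points of $N\ssm 0$ where $\pi$ is
\'etale is open and $T$-stable, and meets both axes of $S$. It therefore
contains $S\ssm 0$. Consider
\[
Y:=\{(g,h)\in N\times S\ |\ \pi(g)=\pi(h)\}.
\]
This set is defined by $m$ homogeneous equations in the irreducible,
positively graded variety $N\times S$ of dimension $m+2$. Now the
intersection of an irreducible projective variety of dimension $m+1$
with a linear space of codimension at most $m$ is connected
\cite[Thm.\ 2.1]{FL}. Applying this to suitable powers of the equations,
we see that $Y\ssm 0$ is connected.

Let $\Delta:=\{(h,h)\ |\ h\in S\}$. Then $\Delta\ssm 0$ is closed in
$Y\ssm 0$, and it is also open, because $\pi$ is \'etale along $S\ssm 0$.
We conclude that $Y=\Delta$. Taking $h=0$ gives $\pi^{-1}(0)=\{0\}$, so the
graded morphism $\pi$ is finite, and hence surjective. Taking $h\neq 0$
gives a fiber of $\pi$ which is a single reduced point, so $\pi$ is
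birational. As $\tau$ is normal, $\pi$ is an isomorphism. This
contradicts the fact that $N$ is singular.
\end{proof}

By a {\em class} we mean the set of positive roots in a coset of
$\Z\ga+\Z\de$. For any set $\sigma$ of roots, let $\Sigma\sigma$ denote
the sum of its elements.

\begin{lemma}
\label{classlem}
Let $\ga$ and $\de$ be linked at $x$, and let $K$ be a class. Then
$|\tau_\ga\cap K|=|\tau_\de\cap K|$. If $\tau_\ga\cap K\neq \tau_\de\cap K$,
then
\begin{equation}
\label{mueq}
\Sigma(\tau_\de\cap K)-\Sigma(\tau_\ga\cap K)=f\de-e\ga
\end{equation}
for some positive integers $e$ and $f$.
\end{lemma}
\begin{proof}
The group $T_{\ga\de}$ fixes $S$ pointwise, and its weight spaces in $\fu$
are the spans $\fu_K$ of the classes. The spaces $T_hN\cap\fu_K$
therefore form a vector bundle on $S\ssm 0$, with limits $\tau_\ga\cap K$
and $\tau_\de\cap K$ along the two axes. This proves the first assertion.

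The Pl\"ucker coordinates of this bundle are polynomials $P_\sigma(u,v)$
with no common zero on $S\ssm 0$, which are unique up to a common scalar.
By equivariance, $P_\sigma$ has weight $\Sigma\sigma$ plus a constant, so
it is a multiple of a monomial. The coordinate indexed by $\tau_\ga\cap K$
does not vanish on the $u$-axis, so it is a nonzero multiple of $u^e$
for some $e\geq 0$. Similarly, the one indexed by $\tau_\de\cap K$ is a
nonzero multiple of $v^f$. Equation (\ref{mueq}) follows. If the two
sets differ, then $v^f/u^e$ tends to zero along the $u$-axis, so $f>0$.
In the same way, $e>0$.
\end{proof}

We say that a class $K$ {\em moves} if $\tau_\ga\cap K\neq\tau_\de\cap K$.
According to Proposition \ref{zak}, some class must move.

\subsection{Linked roots in type C}

\begin{lemma}
\label{longlem}
{\em (a)} Two obtuse roots which are linked at $x$ are both short.

\medskip
\noin
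{\em (b)} If $i<j\leq n$ and $x(i)<x(j)\leq n$, then neither
$\ep_i+\ep_j$ nor $2\ep_i$ lies in $\cT(x)$.
\end{lemma}
\begin{proof}
Suppose that $\ga=\ep_i-\ep_j$ and $\de=2\ep_j$ are linked. The class of
$\ga$ is $\{\ga,\de,\ga+\de,2\ga+\de\}$. Its first two elements lie in both
limits, and the last two differ by $\ga$, so it does not move. Any other
class is a single root, or is contained in
$\{\ep_h\pm\ep_i,\,\ep_h\pm\ep_j\}$ for some $h$. The coefficient of
$\ep_j$ on the left side of (\ref{mueq}) is then at most $2$, while on the
right side it equals $e+2f\geq 3$. Thus no class moves, which proves (a).

In (b), the pattern of $x$ in positions $i,j,\ov{j},\ov{i}$ is $1234$. If
either root lies in $\cT(x)$, then (\ref{tangent}) shows that $r_x>r_w$ on
$R_{i\ov{j}}$ and on its mirror image $R_{j\ov{i}}$. Let $\ga$ and $\de$ be
as above and $z:=xs_\ga s_\de$, which has pattern $2413$. The function
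$r_x-r_z$ takes only the values $0$ and $1$, and vanishes outside these
two rectangles. Hence $z\leq w$, and $\ga$ and $\de$ are linked at $x$,
contrary to (a).
\end{proof}

\begin{lemma}
\label{obtuselem}
Suppose that the obtuse roots in {\em (\ref{obtuse})} are linked at $x$,
and that $j\leq n$. Then $x(j)\leq n$, and we have
\[
\tau_\ga\ssm\tau_\de=\{\ep_i+\ep_k\} \qquad \text{and} \qquad
\tau_\de\ssm\tau_\ga=\{2\ep_j\}.
\]
In particular, $\ep_i+\ep_k$ and $2\ep_j$ lie in $\cT(x)$.
\end{lemma}
\begin{proof}
We have $x(i)<x(j)<x(k)$, and $k\neq\ov{j}$ by Lemma \ref{longlem}(a). For
a class which moves, the difference (\ref{mueq}) equals
\begin{equation}
\label{muA2}
-e\,\ep_i+(e+f)\,\ep_j-f\,\ep_k, \qquad \text{where } e+f\geq 2.
\end{equation}
The class $\{\ga,\de,\ga+\de\}$ does not move, as both limits contain
$\ga$ and $\de$. Let $K$ be the class of positive roots with both ends in
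$\{i,j,k\}$. Each of the remaining classes contains at most one root
involving $\ep_j$, and the coefficient there is $\pm 1$. Here we have used
that $-2\ep_j$ and $-\ep_i-\ep_j$ are negative. By (\ref{muA2}), these
classes do not move either, so $K$ does.

If $x(j)>n$, then neither $2\ep_j$ nor $\ep_j+\ep_k$ lies in $\cT(x)$,
contradicting (\ref{muA2}). Hence $x(j)\leq n$, and Lemma \ref{longlem}(b)
shows that $\ep_i+\ep_j$ and $2\ep_i$ are not in $\cT(x)$. If
$2\ep_k\in\cT(x)$, then $k\leq n$ and $x(k)\leq n$. The same lemma then
excludes $2\ep_j$ and $\ep_j+\ep_k$, which is again impossible. Therefore
\[
K\cap\cT(x)\subset\{\ep_i+\ep_k,\ \ep_j+\ep_k,\ 2\ep_j\}.
\]
The coefficients of $\ep_i$ and $\ep_j$ in (\ref{muA2}) now force
$\ep_i+\ep_k\in\tau_\ga\ssm\tau_\de$ and $2\ep_j\in\tau_\de\ssm\tau_\ga$. The
root $\ep_j+\ep_k$ lies in neither difference, since the two have the same
cardinality.
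\end{proof}

For $\be\in\Gamma(x)$, let $\Gamma_\be$ denote the set of roots in
$\Gamma(xs_\be)$ which are disjoint from $\be$.

\begin{prop}
\label{starprop}
For any $\be\in\Gamma(x)$, no two roots in $\Gamma_\be$ are separated.
Consequently, either all the roots in $\Gamma_\be$ have a common end, or
\begin{equation}
\label{triangle}
\Gamma_\be=\{\ep_h+\ep_i,\ \ep_h+\ep_j,\ \ep_i+\ep_j\}
\end{equation}
for distinct $h$, $i$, $j$, at most two of which lie in $[n]$.
\end{prop}
\begin{proof}
Set $y:=xs_\be$, and suppose that $\ga,\de\in\Gamma_\be$ are separated. As
$N(y)$ is smooth, it contains a surface $S$ as in Lemma \ref{linklem}(b).
We claim that $U_\be S\subset N$. Let $H_\be\cong\SL_2$ be the subgroup
with roots $\pm\be$, which commutes with $S$. For $h\in S$, the projective
line $\dot{x}H_\be hB/B$ contains the point $\dot{y}hB$ of $X_w$. This
point has a dense orbit in the line under
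$\dot{x}(B\cap H_\be)\dot{x}^{-1}\subset B$, so the whole line lies in
$X_w$. Moreover, $x$ sends $\be$, $\ga$, and $\de$ to positive roots. The
claim follows, and in particular $\ga$ and $\de$ are linked at $x$.

We show next that $\tau_\ga$ and $\tau_\de$ contain the same roots disjoint
from $\be$. Let $\fu'\subset\fu$ be the span of all such roots, and let
$T'\subset T$ be the subtorus defined by $\ep_i=1$ for every $i\in[n]$
which is not an index of $\be$. The group $D:=T'\cap\ker\be$ has fixed
space $\fu_\be\oplus\fu'$. The torus $T'$ fixes $\fu'$ and is transitive on
$\fu_\be\ssm 0$, hence
\[
N^D\ssm \fu'=(\fu_\be\ssm 0)\times M
\]
for a closed subvariety $M\subset\fu'$ containing $S$. The fixed locus
$N^D$ is smooth away from $0$, so $M$ is smooth everywhere. At a point
$(g,h)$ with $g\in\fu_\be\ssm 0$ and $h\in S$, the $D$-fixed part of the
tangent space to $N$ is $\fu_\be\oplus T_hM$. By continuity, this remains
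true when $g=0$ and $h\neq 0$. Letting $h$ tend to $0$ along either axis,
we obtain
\[
\tau_\ga^D=\fu_\be\oplus T_0M=\tau_\de^D.
\]

By Proposition \ref{zak}, some root $\eta$ lies in exactly one of
$\tau_\ga$ and $\tau_\de$. We have just seen that $\eta$ must share an
index with $\be$, and this index occurs in neither $\ga$ nor $\de$. If
$\ga$ and $\de$ are obtuse, this contradicts Lemma \ref{obtuselem}. If they
are disjoint, then $\eta$ is disjoint from one of them, say $\de$. The
class of $\eta$ is then contained in $\eta+\Z\ga$, and does not move, by
(\ref{mueq}). This contradiction proves the first assertion.

Regard the roots in $\Gamma_\be$ as the edges of a graph, possibly with
loops, on the set $[2n]$ of ends. Any two edges meet, so the graph is a
star or a triangle. Suppose that (\ref{triangle}) holds with
$h,i,j\leq n$. Each root in $\Gamma(y)$ has an end where the value of $y$
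is at most $n$, so we may assume that $i<j$ and $y(i),y(j)\leq n$. The
pattern of $y$ in positions $i,j,\ov{j},\ov{i}$ is $1234$ or $2143$, and in
either case $y<ys_{2\ep_j}<ys_{\ep_i+\ep_j}$. Thus $2\ep_j\in\Gamma_\be$,
contrary to (\ref{triangle}).
\end{proof}

\section{Components of the singular locus}
\label{singloci}

We continue to assume that $X_x$ is an irreducible component of
$\Sing X_w$.

\subsection{Supports of the invariant curves}

\begin{prop}
\label{twoprop}
There exist $a\leq b$ in $[n]$ such that the support of every root in
$\Gamma(x)$ contains $a$ or $b$.
\end{prop}
\begin{proof}
The supports are intervals. Let $a$ be the least of their right
endpoints, and $b$ the greatest of their left endpoints. If $b\leq a$,
then every support contains $b$, and the pair $(b,b)$ will do. Assume that
$a<b$, and set $j:=a+1$ and $k:=b$. There are roots
\[
\de_1=\ep_i-\ep_j \quad (i<j) \qquad \text{and} \qquad
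\de_3=\ep_k-\ep_l \quad (k<l\leq \ov{k})
\]
in $\Gamma(x)$. Suppose that the support of $\de_2\in\Gamma(x)$ contains
neither $a$ nor $b$. Then $\de_2=\ep_g-\ep_h$ with $j\leq g<h\leq k$.

Observe that if $\be,\ga\in\Gamma(x)$ are disjoint and have disjoint
supports, then $\ga\in\Gamma_\be$. Indeed, for each $c\leq n$, the set
$xs_\be s_\ga[c]$ equals $xs_\be[c]$ or $xs_\ga[c]$. If $g>j$, it follows that
the separated roots $\de_2$ and $\de_3$ lie in $\Gamma_{\de_1}$. If $h<k$,
then the separated roots $\de_1$ and $\de_2$ lie in $\Gamma_{\de_3}$. Both
contradict Proposition \ref{starprop}. We deduce that
$\de_2=\ep_j-\ep_k$, and that no other root in $\Gamma(x)$ has support in
$[j,k-1]$.

The roots in $\Gamma(x)$ with support in $[i,k-1]$ span a face of the
weight cone. Apart from $\de_2$, they have the form $\ep_g-\ep_h$ with
$i\leq g<j\leq h\leq k$. Define a linear form $\varphi$ by
$\varphi(\ep_c):=1$ for $i<c<j$, $\varphi(\ep_c):=-1$ for $j<c<k$, and
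$\varphi(\ep_c):=0$ for the other indices $c$. Then $\varphi$ is
nonnegative on these roots, and vanishes only on $\de_1$, $\de_2$, and
possibly $\de_1+\de_2$. Thus $\de_1$ and $\de_2$ span a face, and are linked
by Lemma \ref{linklem}. Lemma \ref{obtuselem} gives $2\ep_j\in\cT(x)$, so
Lemma \ref{longlem}(b) implies that
\begin{equation}
\label{xk}
x(k)>n.
\end{equation}
In particular $2\ep_k\notin\Gamma(x)$, and so $k<l<\ov{k}$.

The roots in $\Gamma(x)$ with support in $[j,n]$ also span a face. Apart
from $\de_2$, they have the form $\ep_g-\ep_h$ with
$j\leq g\leq k<h\leq\ov{g}$. Define $\psi$ by
$\psi(\ep_j)=\psi(\ep_k)=\psi(\ep_l):=1$, $\psi(\ep_c):=2$ for $j<c<k$, and
$\psi(\ep_c):=0$ for the other indices. Then $\psi$ is nonnegative on these
roots, and vanishes only on $\de_2$, $\de_3$, and possibly $\de_2+\de_3$.
Hence $\de_2$ and $\de_3$ are linked as well. Lemma \ref{obtuselem} now
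gives $x(k)\leq n$, which contradicts (\ref{xk}).
\end{proof}

\subsection{The leading root}

Let $p\leq n$ be the first position where $x$ and $w$ differ. Every
$z\in[x,w]$ agrees with $x$ before position $p$. The roots in $\Gamma(z)$
therefore have no index less than $p$, and their coefficients of $\ep_p$
are nonnegative. Some root in $\Gamma(x)$ has index $p$. Otherwise, since
$\Gamma(x)$ spans the weight cone, the first $p$ columns of every
$g\in N(x)$ would be those of the identity matrix, and we would have
$w[p]=x[p]$.

\begin{defn}
The {\em leading root} of $x$ is the root $\be=\ep_p-\ep_q$ in $\Gamma(x)$
for which $q$ is largest.
\end{defn}

\begin{prop}
\label{leadprop}
Let $\be=\ep_p-\ep_q$ be the leading root of $x$, and set $y:=xs_\be$. Then
every root in $\Gamma(y)\ssm\Gamma_\be$ has $p$ or $\ov{q}$ as an end.
\end{prop}
\begin{proof}
No root in $\Gamma(y)$ has the end $\ov{p}$. If the proposition fails, then
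$\be$ is short and $\Gamma(y)$ contains a root $\ga=\ep_q-\ep_k$ with
$q<k<\ov{p}$. Note that $y(q)=x(p)$.

\medskip
\noin
{\bf Case 1.} $k=\ov{q}$.

\medskip
Here $q\leq n$ and $x(p)\leq n$. In positions $p,q,\ov{q},\ov{p}$, the
pattern of $x$ is $1234$, $1324$, or $2413$, and that of $ys_\ga\leq w$ is
$2413$, $3412$, or $4321$, respectively. In the first case, $\be$ and
$2\ep_q$ are linked at $x$, contrary to Lemma \ref{longlem}(a). In the
second, the inequalities $1324<2413<3412$ show that
$\ep_p-\ep_{\ov{q}}\in\Gamma(x)$. In the third, $2413<3412<4321$ shows that
$\ep_p-\ep_{\ov{p}}\in\Gamma(x)$. Both contradict the choice of $q$.

\medskip
\noin
{\bf Case 2.} $k\neq\ov{q}$.

\medskip
We have $x(p)<x(k)$. If $x(k)<x(q)$, then
\[
x<xs_{\ep_p-\ep_k}<xs_{\ep_p-\ep_k}s_\be=ys_\ga\leq w,
\]
which contradicts the choice of $q$. Thus $x(p)<x(q)<x(k)$, so that
$x<xs_\ga<xs_\be s_\ga\leq w$, and the obtuse roots $\be$ and $\ga$ are
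linked at $x$. If $q>n$, then Lemma \ref{obtuselem} for the triple
$(\ov{k},\ov{q},\ov{p})$ places the negative root $-\ep_p-\ep_k$ in $\cT(x)$.
Hence $q\leq n$, and the lemma for $(p,q,k)$ gives
\[
x(q)\leq n, \qquad 2\ep_q\in\cT(x), \qquad \ep_p-\ep_{\ov{k}}\in\cT(x).
\]

Suppose that $k<\ov{q}$. Then $\ov{k}>q$, so
$\ep_p-\ep_{\ov{k}}\notin\Gamma(x)$, and (\ref{noncurve}) shows that $k\leq n$
and $x(k)\leq n$. But then $2\ep_q\notin\cT(x)$, by Lemma \ref{longlem}(b).

Suppose finally that $k>\ov{q}$. Let $Q:=[q,\ov{q}-1]$, and note that
$r_y(c,e)=r_x(c,e)$ for $c\in Q$. Since $\ga\in\Gamma(y)$, we have $r_y>r_w$
on $Q\times[x(p),x(q)-1]$, and therefore on its mirror image
$Q\times[x(\ov{q}),x(\ov{p})-1]$. Since $2\ep_q\in\cT(x)$, we also have
$r_y>r_w$ on $Q\times[x(q),x(\ov{q})-1]$. The union of these three
rectangles is $Q\times[y(q),y(\ov{q})-1]$. We conclude that
$2\ep_q\in\Gamma(y)$, which was ruled out in Case 1.
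\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem A]
Choose $a$ and $b$ as in Proposition \ref{twoprop}, and let $W'$ be the
stabilizer of $[a]$ and $[b]$ in $W_n$. The element $z:=w_{x[a],x[b]}$ lies
in $xW'$ and satisfies $x\leq z\leq w$, so the interval $[x,z]$ is contained
in $xW'$. If $x\neq z$, then there is a reflection $s_\ga\in W'$ with
$x<xs_\ga\leq z$. The support of $\ga\in\Gamma(x)$ contains neither $a$ nor
$b$, a contradiction. This proves (a).

Let $\be=\ep_p-\ep_q$ and $y$ be as in Proposition \ref{leadprop}. At most
$2n-1$ roots have a given end, so Propositions \ref{starprop} and
\ref{leadprop} give $|\Gamma(y)|\leq 3(2n-1)$. The smooth slice $N(y)$ is
equivariantly isomorphic to its tangent space at $0$, hence
$\ell(w)-\ell(y)=|\Gamma(y)|$. Moreover, the identity
\begin{equation}
\label{codim}
\ell(w)-\ell(x)=|\Gamma(y)|+\ell(y)-\ell(x)
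\end{equation}
has the following interpretation. The difference $\ell(y)-\ell(x)$ is at
most the number of positive roots which $x$ keeps positive and $y$ makes
negative. Such a root $\eta$ does not lie in $\Gamma(y)$. Since
$y\eta=x\eta-\langle\eta,\be^\vee\rangle\, x\be$, we must have
$\langle\eta,\be^\vee\rangle>0$, so $\eta$ has $p$ or $\ov{q}$ as an end. The
right side of (\ref{codim}) is therefore also at most $3(2n-1)$, which
proves (c).

In part (b) we may assume that $c\geq p$. Choose $g\in N(y)$ with
$\dot{y}g\in BwB$. The minor of $\dot{y}g$ in the first $c$ columns and the
rows $w[c]$ is nonzero, and row $j$ of $g$ is proportional to row $y(j)$ of
$\dot{y}g$. It follows that
\[
|x[c]\ssm w[c]|=|w[c]\ssm x[c]|\leq \rank A,
\]
where $A$ is the submatrix of $g$ in the columns $i\leq c$ and the rows $j$
with $y(j)\notin x[c]$, that is, with $s_\be(j)>c$. We will cover the
nonzero entries of $A$ by four rows or columns.

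A diagonal entry of $g$ which occurs in $A$ lies in column $p$ or column
$\ov{q}$. If $i\neq j$ and $g_{ji}\neq 0$, then the root
$\eta:=\ep_i-\ep_j$ is a positive combination of roots in $\Gamma(y)$. If one
of these has the end $p$, then so does $\eta$. If none does, but one has the
end $\ov{q}$, then so does $\eta$, by Proposition \ref{leadprop}. In the
remaining case, $\eta$ is a combination of roots in $\Gamma_\be$.

The entries whose weight has the end $p$ or $\ov{q}$ lie in columns $p$,
$\ov{q}$ and rows $\ov{p}$, $q$ of $g$. Row $q$ does not occur in $A$, because
$s_\be(q)=p\leq c$. Row $\ov{p}$ occurs only if $\ov{q}=s_\be(\ov{p})>c$, in
which case column $\ov{q}$ does not. Two lines of $A$ therefore cover all of
these entries, together with the diagonal ones.

Two more lines cover the rest, by Proposition \ref{starprop}. If the roots
in $\Gamma_\be$ have a common end $h$, we take column $h$ and row $\ov{h}$. If
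they form a triangle, we take the columns indexed by its vertices, at most
two of which occur in $A$. We conclude that $\rank A\leq 4$.
\end{proof}

\begin{proof}[Proof of Theorem B]
By (\ref{test}), we have $X_x\subset\Sing X_w$ for every $x\in\cS(w)$. By
Theorem A, the set $\cS(w)$ contains the index of every component of
$\Sing X_w$. These indices are therefore exactly its maximal elements.

There are $O(n^2)$ pairs $(a,b)$, and $O(n^8)$ ways to exchange at most four
entries in each of $w[a]$ and $w[b]$. For each of the resulting $O(n^{18})$
pairs $(I,J)$, we compute $w_{I,J}$, or find that it does not exist, by
Lemma \ref{maxlem}. Evaluating $t_w$ and selecting the maximal elements then
take polynomially many comparisons of rank functions.
\end{proof}

\begin{example}
Let $w:=4231$ in $W_2$, of length $3$. For $I=J=\{1,2\}$ we obtain
$x=w_{I,J}=2143$, of length $1$, with
\[
\Gamma(x)=\{2\ep_1,\ 2\ep_2\} \qquad \text{and} \qquad
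\cT(x)=\{2\ep_1,\ \ep_1+\ep_2,\ 2\ep_2\}.
\]
Thus $t_w(x)=3>2$, and $X_x$ is a component of $\Sing X_w$. The two roots in
$\Gamma(x)$ are disjoint and are not linked.
\end{example}

\begin{example}
\label{C3ex}
Let $w:=451623$ in $W_3$, of length $5$. For $I=\{1\}$ and $J=\{1,2,4\}$ we
obtain $x=w_{I,J}=142536$, of length $2$, with
\[
\Gamma(x)=\cT(x)=\{\ep_1-\ep_2,\ \ep_1-\ep_3,\ \ep_2+\ep_3,\ 2\ep_3\}.
\]
The elements which cover $x$ in $[x,w]$ are $412563$, $241635$, $153426$, and
$145236$, and $t_w$ equals $2$ on each of them. Hence $X_x$ is a component of
$\Sing X_w$. The supports of $\ep_1-\ep_2$ and $2\ep_3$ are $\{1\}$ and
$\{3\}$, so one cannot always take $a=b$ in Theorem A(a). The obtuse roots
$\ga:=\ep_1-\ep_3$ and $\de:=\ep_2+\ep_3$ are linked at $x$, since
$xs_\de s_\ga=351624\leq w$. The situation of Lemma \ref{obtuselem} therefore
does occur.
\end{example}

\subsection{Symplectic degeneracy loci}

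Let $E_e:=\langle e_1,\ldots,e_e\rangle$. The variety $X_w$ is the locus of
isotropic flags $F_\bullet$ such that $\dim(F_c\cap E_e)\geq r_w(c,e)$ for all
$c$ and $e$. Our results show that its singularities are detected by a number
of further rank conditions which does not depend on $n$.

\begin{cor}
Let $X_x$ be an irreducible component of $\Sing X_w$. There is a set $\Omega$
of at most eight pairs $(c,e)$ such that $X_x$ is an irreducible component of
the locus
\[
\{F_\bullet\in X_w\ |\ \dim(F_c\cap E_e)\geq r_x(c,e) \ \text{ for all }
(c,e)\in\Omega\}.
\]
Moreover, we have $r_x\leq r_w+4$ everywhere.
\end{cor}
\begin{proof}
Inversion in $G$ shows that $X_{x^{-1}}$ is a component of $\Sing X_{w^{-1}}$.
Let $(a,b)$ and $(a',b')$ be given by Proposition \ref{twoprop} for $x$ and
$x^{-1}$, respectively, and set
\[
\Omega:=\{a,b\}\times\{a',\,b',\,2n-a',\,2n-b'\}.
\]
If $\ga=\ep_i-\ep_j\in\Gamma(x)$ with $i<j\leq\ov{i}$, then $R_{ij}$ meets
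$\Omega$, so $r_{xs_\ga}<r_x$ at some point of $\Omega$. Any $z$ with
$x<z\leq w$ lies above one of the $xs_\ga$, and hence $X_z$ is not contained in
the above locus. As the locus is $B$-stable and contains $X_x$, the first
assertion follows. The second is a consequence of Theorem A(b).
\end{proof}

\begin{thebibliography}{KLR}

\bibitem[B]{B} S. Billey : {\em Pattern avoidance and rational smoothness of
Schubert varieties}, Adv. Math. {\bf 139} (1998), 141--156.

\bibitem[BL]{BL} S. Billey and V. Lakshmibai : {\em Singular loci of Schubert
varieties}, Progress in Math. 182, Birkh\"auser, Boston, 2000.

\bibitem[BP]{BP} S. Billey and A. Postnikov : {\em Smoothness of Schubert
varieties via patterns in root subsystems}, Adv. in Appl. Math. {\bf 34}
(2005), 447--466.

\bibitem[BW]{BW} S. Billey and G. Warrington : {\em Maximal singular loci of
Schubert varieties in $SL(n)/B$}, Trans. Amer. Math. Soc. {\bf 355} (2003),
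3915--3945.

\bibitem[BB]{BB} A. Bj\"orner and F. Brenti : {\em Combinatorics of Coxeter
groups}, Graduate Texts in Math. 231, Springer, New York, 2005.

\bibitem[BrP]{BrP} M. Brion and P. Polo : {\em Generic singularities of certain
Schubert varieties}, Math. Z. {\bf 231} (1999), 301--324.

\bibitem[CK]{CK} J. B. Carrell and J. Kuttler : {\em Smooth points of
$T$-stable varieties in $G/B$ and the Peterson map}, Invent. Math. {\bf 151}
(2003), 353--379.

\bibitem[C]{C} A. Cortez : {\em Singularit\'es g\'en\'eriques et
quasi-r\'esolutions des vari\'et\'es de Schubert pour le groupe lin\'eaire},
Adv. Math. {\bf 178} (2003), 396--445.

\bibitem[FL]{FL} W. Fulton and R. Lazarsfeld : {\em Connectivity and its
applications in algebraic geometry}, Lecture Notes in Math. 862, 26--92,
Springer, Berlin, 1981.

\bibitem[KLR]{KLR} C. Kassel, A. Lascoux, and C. Reutenauer : {\em The singular
locus of a Schubert variety}, J. Algebra {\bf 269} (2003), 74--108.

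\bibitem[KL]{KL} D. Kazhdan and G. Lusztig : {\em Representations of Coxeter
groups and Hecke algebras}, Invent. Math. {\bf 53} (1979), 165--184.

\bibitem[Ku]{Ku} S. Kumar : {\em The nil Hecke ring and singularity of Schubert
varieties}, Invent. Math. {\bf 123} (1996), 471--506.

\bibitem[La]{La} V. Lakshmibai : {\em On tangent spaces to Schubert varieties},
J. Algebra {\bf 230} (2000), 222--244.

\bibitem[LR]{LR} V. Lakshmibai and K. N. Raghavan : {\em Standard monomial
theory}, Encyclopaedia of Math. Sciences 137, Springer, Berlin, 2008.

\bibitem[LSa]{LSa} V. Lakshmibai and B. Sandhya : {\em Criterion for smoothness
of Schubert varieties in $Sl(n)/B$}, Proc. Indian Acad. Sci. Math. Sci. {\bf
100} (1990), 45--52.

\bibitem[LSe]{LSe} V. Lakshmibai and C. S. Seshadri : {\em Singular locus of a
Schubert variety}, Bull. Amer. Math. Soc. {\bf 11} (1984), 363--366.

\bibitem[M]{M} L. Manivel : {\em Le lieu singulier des vari\'et\'es de
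Schubert}, Internat. Math. Res. Notices (2001), no. 16, 849--871.

\bibitem[Ma]{Ma} M. Marietti : {\em Bruhat intervals and parabolic cosets in
arbitrary Coxeter groups}, J. Algebra {\bf 614} (2023), 1--4.

\bibitem[R]{R} R. W. Richardson : {\em Intersections of double cosets in
algebraic groups}, Indag. Math. (N.S.) {\bf 3} (1992), 69--77.

\bibitem[Z]{Z} F. L. Zak : {\em Tangents and secants of algebraic varieties},
Transl. Math. Monographs 127, Amer. Math. Soc., Providence, 1993.

\end{thebibliography}

\end{document}
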